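\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\C}{\mathrm{C}^\bullet}
\newcommand{\chains}{\mathrm{C}_\bullet}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Iso}{\operatorname{Iso}}

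\begin{document}

\title{Cochain operations of bounded arity and nilpotent loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $E_\infty$-structure on the integral cochains of a finite connected complex is filtered by arity, and the Kan loop group of the complex is filtered by its lower central series. We prove that these two filtrations classify complexes in the same way, up to a polynomial change of index. The quotient of class $s$ determines the cochains through arity $s$ and, in dimension at most $d$, the cochains through arity $4ds^{12}$ determine the quotient of class $s$. The fundamental group is arbitrary. In arity two nothing is lost: Steenrod's cup-$i$ products, up to quasi-isomorphism, and the quotient of class two determine each other. We deduce that the arity needed in Mandell's classification of simply connected complexes grows exponentially with the dimension.
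\end{abstract}

\maketitle

\section{Introduction}

The Dold-Kan correspondence identifies the chains of a reduced simplicial set $X$, up to a shift, with the abelianization of its Kan loop group $GX$. Each side of this identification is the first stage of a tower. On one side are the nilpotent quotients $G_sX=GX/\Gamma_{s+1}GX$ studied by Curtis. On the other, we remember more and more of the $E_\infty$-structure on cochains, beginning with the cup-$i$ products:
\begin{equation*}
\begin{tikzcd}[column sep=small]
G_1X \ar[d, leftrightarrow] & G_2X \ar[l] \ar[d, dashed, leftrightarrow] & G_3X \ar[l] \ar[d, dashed] & \cdots \ar[l] & GX \ar[l] \ar[d] \\
\text{cochains} & \text{cup-$i$ products} \ar[l] & \text{arity}\le 3 \ar[l] & \cdots \ar[l] & E_\infty\text{-algebra.} \ar[l]
\end{tikzcd}
\end{equation*}

Medina-Mardones \cite{MM} obtained a non-linear Dold-Kan Theorem for globular sets from operations of arity two, and proposed that operations of higher arity should give one for simplicial sets. His statements concern strict maps. We consider the question up to quasi-isomorphism. There the basic result is Mandell's theorem \cite{M06} that the whole $E_\infty$-algebra of integral cochains determines a nilpotent space of finite type. It leaves open what the operations of a given arity know about a space.

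We will answer this by comparing the two towers. We construct the dashed arrows, and we show that the lower tower determines the upper one after a change of index that is polynomial in $s$ and linear in the dimension. The comparison is integral, accounts for all torsion, and applies to every finite connected complex. Its first stage is the Dold-Kan correspondence, and its second identifies the homotopical content of the cup-$i$ products.

We will then apply it to simply connected complexes of dimension $d$. The arity required to classify them turns out to be bounded, above and below, by exponential functions of $d$.

\section{Cochains through arity $r$ and nilpotent loop groups}

In this section we define the two equivalence relations to be compared and state the main results.

By a \textbf{complex} we mean a simplicial set with one vertex and finitely many non-degenerate simplices. Every finite connected CW-complex is homotopy equivalent to a complex of no larger dimension. Maps and homotopies are pointed. We write $\chains(X)$ and $\C(X)$ for reduced normalized chains and cochains, with integer coefficients unless others are shown. Degrees are homological, so cochains lie in negative degrees.

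\subsection{$E_\infty$-algebras}

Let $\E$ be the Barratt-Eccles chain operad with its arity zero part removed. An \textbf{algebra} will be an $\E$-algebra. The operad $\E$ contains the associative operad, and it acts naturally on cochains, with $\E(2)$ acting by the cup-$i$ products \cite{BF}. Each operation is a signed sum of products of its arguments evaluated on faces. The same formulas therefore make the normalization $NO$ of a cosimplicial commutative ring $O$ into an algebra. It is the totalization of $O$ in the model category of algebras, hence its homotopy limit.

Let $\K$ be the operadic bar construction of $\E$. Each $\K(m)$ is a bounded below complex of finitely generated free $\Z[\Sigma_m]$-modules. An algebra $A$ has a bar complex and a bar-cobar construction
\begin{equation*}
BA=\Big(\bigoplus_{m\ge1}\K(m)\otimes_{\Sigma_m}A^{\otimes m},\ \partial\Big),\qquad MA=\big(\E(BA),\ \partial\big).
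\end{equation*}
If $A$ is degreewise free over $\Z$, over the $p$-adic integers $\Z_p$, or over a field, then $MA\to A$ is a surjective cofibrant resolution \cite{F09}. Thus $BA$ computes the derived indecomposables of $A$, and $B$ preserves homotopy pushouts.

\subsection{Morphisms through arity $r$}

A \textbf{weight filtration} on $A$ is an exhaustive filtration by subcomplexes $0=F_0\subset F_1\subset\cdots$, with degreewise free quotients, such that the operations add weights. It induces filtrations on $BA$ and $MA$. Let $M_rA\subset MA$ be the subalgebra generated by $F_rBA$. Then $M_wA$ is obtained from $M_{w-1}A$ by attaching the complex of cells $B(\gr A)_w$, where the subscript denotes weight. In particular, it is cofibrant.

\begin{lemma}\label{cells}
Let $A$ be an algebra with a weight filtration.
\begin{enumerate}[a)]
\item For $w\le r$ the map $F_wM_rA\to F_wA$ is a surjective quasi-isomorphism.
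\item A filtered map that is a quasi-isomorphism on $\gr$ induces a quasi-isomorphism on $M_r$.
\item If $B(\gr A)_w$ has no homology in degrees $\le1$ for all $w>r$, then every algebra map from $M_rA$ to the cochains of a complex extends to $MA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a), note that $F_wM_rA=F_wMA$ and $\gr MA=M(\gr A)$. For b), filter by weight and then by the number of generators. This reduces us to the free algebra on $B(\gr A)_{\le r}$, and $\E$ and $\K$ are $\Sigma$-free. For c), the obstruction to extending from $M_{w-1}A$ to $M_wA$ is a homotopy class of chain maps out of $\Sigma^{-1}B(\gr A)_w$. This complex is homotopy equivalent to one concentrated in positive degrees, so the class is zero.
\end{proof}

We always filter the cochains of a complex by putting them in weight one.

\begin{definition}
An \textbf{$r$-morphism} from $X$ to $Y$ is an algebra map $M_r\C(Y)\to\C(X)$. Its \textbf{linear part} is the chain map $\chains(X)\to\chains(Y)$ dual to its restriction to $\C(Y)$. We write $X\sim_rY$ if there is an $r$-morphism whose linear part is a quasi-isomorphism.
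\end{definition}

\begin{remark}
An $r$-morphism consists of maps $\K(m)\otimes_{\Sigma_m}\C(Y)^{\otimes m}\to\C(X)$ for $m\le r$, satisfying the equations of an $E_\infty$-morphism in those arities. By \cite{F09}, $X\sim_rY$ says that the cochains are quasi-isomorphic as algebras over the cobar construction of $\K_{\le r}$. This is the operad generated by the part of arity at most $r$ of a cofibrant $E_\infty$-operad; see \cite{He} for such truncations. For $r=2$ it is the free operad on $\E(2)$, whose algebras are dual to the cosymmetric coalgebras of \cite{MM} with the counit removed.
\end{remark}

\subsection{Nilpotent loop groups}

Let $G$ be Kan's loop group functor and $\Wb$ its right adjoint \cite{May}. The group $GX$ is levelwise free, and $\Wb(G_1X)$ is the reduced free simplicial abelian group on $X$. A homomorphism $G_sX\to G_sY$ is the same as a map $X\to\Wb G_sY$. Its abelianization corresponds to a chain map $\chains(X)\to\chains(Y)$, which we again call the \textbf{linear part}.

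\begin{definition}
We write $X\approx_sY$ if there is a homomorphism $G_sX\to G_sY$ whose linear part is a quasi-isomorphism.
\end{definition}

The layers of $G_sX$ are the free Lie powers $\Lie_m(G_1X)$. Hence $X\approx_sY$ says that $G_sX$ and $G_sY$ are weakly equivalent as simplicial groups of class at most $s$. We can now state the main theorem.

\begin{theorem}\label{main}
Let $X$ and $Y$ be complexes of dimension at most $d$, with $d\geq 1$, and let $s\ge1$.
\begin{enumerate}[i)]
\item If $X\approx_sY$, then $X\sim_sY$.
\item If $X\sim_RY$ for $R=4ds^{12}$, then $X\approx_sY$.
\end{enumerate}
In both cases the linear part can be preserved up to chain homotopy.
\end{theorem}

Taking $\pi_0$ in ii), we see that the cochains through arity $4ds^{12}$ determine the group $\pi_1/\Gamma_{s+1}\pi_1$, torsion included. For $s=2$ there is an exact statement.

\begin{theorem}\label{two}
For any complexes $X$ and $Y$, a homotopy class of chain maps contains the linear part of a $2$-morphism if and only if it contains the linear part of a homomorphism $G_2X\to G_2Y$. In particular, $X\sim_2Y$ if and only if $X\approx_2Y$.
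\end{theorem}

Theorem \ref{main}\,i) and Theorem \ref{two} are proved in Section 4, and Theorem \ref{main}\,ii) in Section 5.

\begin{remark}
The closest earlier results are Mandell's \cite{M01,M06}, which use every arity, and we will apply them to spaces whose homotopy groups are finite $p$-groups. The integral models of Yuan \cite{Y} and Horel \cite{Ho} use structure beyond the $E_\infty$-algebra of integral cochains. Porter and Suciu \cite{PS} recover torsion-free nilpotent quotients of the fundamental group from cup-one products together with binomial operations. Biedermann and Dwyer \cite{BD} relate the lower central series of $GX$ to a different tower, that of Goodwillie.

We have not optimized the exponent $12$, and we do not know whether the factor $d$ is needed. Part ii) is a statement about equivalences, and we make no claim about arbitrary $R$-morphisms.
\end{remark}

\section{Simply connected complexes}

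In this section we determine, up to the base of the exponential, how much of the $E_\infty$-structure Mandell's theorem needs. Let $a(d)$ be the least $r$ such that any two simply connected complexes of dimension at most $d$ with $X\sim_rY$ are homotopy equivalent.

\begin{corollary}
For $d\ge18$ we have $\;3^{\lfloor (d-2)/8\rfloor}\le a(d)\le 4d\cdot2^{12d}$.
\end{corollary}

\begin{proof}
Curtis \cite{Cu} proved that $\pi_q\Gamma_rH=0$ for $r>2^q$ when $H$ is a connected free simplicial group. So for $s=2^d$, any map $X\to\Wb G_sY$ lifts to $\Wb GY\simeq Y$. If its linear part is a quasi-isomorphism, the lift is a homotopy equivalence. The upper bound now follows from Theorem \ref{main}\,ii).

For the lower bound let $j\ge2$, $n=4j+2$, and $L^i=S^{i-1}\cup_3e^i$. Adams \cite[Theorem 1.7 and \S12]{Ad} constructed a stable map $v:L^{i+4}\to L^i$ for which the composite
\begin{equation*}
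\theta:\ S^{n+4j-1}\subset L^{n+4j}\xrightarrow{\ v\ }\cdots\xrightarrow{\ v\ }L^n\to S^n
\end{equation*}
is essential. These maps exist unstably because $n\ge10$. We claim that $\theta$ becomes null in $\Wb G_rS^n$ for $r=3^j-1$.

Put $V=G_1S^n$. The fiber of $\Wb G_mS^n\to\Wb G_{m-1}S^n$ is $\Wb\Lie_mV$, and the homotopy classes of maps from $L^i$ to it form the group $\pi_{i-1}(\Lie_mV\otimes\F_3)$. For $i\le n+4j$ this group vanishes unless $m$ is a power of $3$, by an argument of Dold and Puppe \cite{DP}. Namely, the functor $U\mapsto\pi_q\Lie_m(V\otimes U)$ on $\overline{\F}_3$-vector spaces is additive for $q<2n-2$, since the cross effects have no homotopy there. A scalar $\lambda$ acts on it by $\lambda^m$, so $\lambda\mapsto\lambda^m$ must be additive if the functor is non-zero.

Suppose $L^{n+4k}\to S^n$ is null in $\Wb G_{m-1}S^n$, with $k\le j$. Then its composite to $\Wb G_mS^n$ lifts to the fiber. If $m$ is not a power of $3$, the lift is null. In any case it becomes null after composing with $v$, because $v$ is null on chains and the fiber is a simplicial abelian group. There are $j$ powers of $3$ up to $r$, which proves the claim.

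Let $X=S^n\cup_\theta e^{8j+2}$ and $Y=S^n\vee S^{8j+2}$. These are not homotopy equivalent, since $S^n$ is not a retract of $X$. By the claim, $S^n\to\Wb G_rS^n$ extends over $X$. Together with the pinch map $X\to X\vee S^{8j+2}$, this gives a map $X\to\Wb G_rY$ whose linear part is a quasi-isomorphism. Hence $X\sim_rY$ by Theorem \ref{main}\,i), and $a(8j+2)\ge3^j$.
\end{proof}

\section{Polynomial cochains}

In this section we replace $\C(Y)$ by a filtered algebra of polynomial functions on $\Wb GY$. Integer-valued polynomial cochains were used in homotopy theory by Ekedahl \cite{Ek}. From now on we write $H=GY$ and $V=G_1Y$.

\subsection{Polynomial functions on free groups}

Let $\Pi$ be a finitely generated free group with abelianization $U$, and let $I\subset\Z[\Pi]$ be the augmentation ideal. By the theorems of Magnus and Witt \cite[Part I, Chapter IV]{Se}, the associated graded of $\Z[\Pi]$ is the tensor algebra $T(U)$, and $\Gamma_m\Pi/\Gamma_{m+1}\Pi=\Lie_mU$ is a direct summand of $U^{\otimes m}$. The ring of \textbf{polynomial functions} on $\Pi$ is
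\begin{equation*}
\Ob(\Pi)=\bigcup_wF_w\Ob(\Pi),\qquad F_w\Ob(\Pi)=\Hom\big(\Z[\Pi]/I^{w+1},\Z\big).
\end{equation*}
The same definition for a finite product of free groups gives the tensor product of these filtered rings. Homomorphisms, multiplication and inversion induce filtered maps.

Choose ordered elements $c_i\in\Gamma_{m_i}\Pi$ lifting bases of the groups $\Lie_mU$. Modulo $\Gamma_{w+1}\Pi$, every element is uniquely a product $\prod c_i^{x_i}$. By the Poincar\'e-Birkhoff-Witt theorem, the products $\prod(c_i-1)^{j_i}$ with $\sum j_im_i\le w$ form a basis of $\Z[\Pi]/I^{w+1}$. The dual basis of $F_w\Ob(\Pi)$ is
\begin{equation}\label{basis}
\prod_i\binom{x_i}{j_i},\qquad \sum_ij_im_i\le w.
\end{equation}

Each $(\Wb H)_n=H_{n-1}\times\dots\times H_0$ is a product of free groups, so $\Ob(\Wb H)$ is a filtered cosimplicial ring. Its reduced normalization
\begin{equation*}
P\subset\C(\Wb H)
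\end{equation*}
is an algebra with a weight filtration, which we call the \textbf{polynomial cochains} of $Y$.

\begin{lemma}\label{poly}
Restriction along $Y\to\Wb H$ is a filtered map $P\to\C(Y)$. It is an isomorphism on $F_1$ and a quasi-isomorphism on $\gr$.
\end{lemma}

\begin{proof}
The complex $F_1P$ consists of the linear cochains on $\Wb V$, and these are the cochains of $Y$. The complex $\gr P$ is dual to the part of positive weight of the $\Wb$-construction of the simplicial ring $T(V)$, which computes $\Z\otimes^{\mathbb L}_{T(V)}\Z$. The resolution $0\to T(V)\otimes V\to T(V)\to\Z\to0$ shows that this is acyclic in weights at least $2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}\,i)}

The functions in $F_sP$ factor through $\Wb G_sY$, so $M_sP\to P$ lands in $\C(\Wb G_sY)$. A map $X\to\Wb G_sY$ therefore induces an algebra map $M_sP\to\C(X)$. By Lemmas \ref{cells} and \ref{poly}, $M_sP\to M_s\C(Y)$ is a quasi-isomorphism of cofibrant algebras. Composing with a homotopy inverse gives an $s$-morphism with the same linear part up to homotopy. This argument applies to any linear part. \qed

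\subsection{Proof of Theorem \ref{two}}

We first record an observation that will be used again. A polynomial functor applied to a simplicial free module with bounded normalization again has bounded normalization \cite{DP}. Its totalization is then a finite homotopy limit, and commutes with homotopy orbits. By the Eilenberg-Zilber theorem, for a cosimplicial module $O$ obtained in this way we have
\begin{equation}\label{tot}
\big((NO)^{\otimes m}\big)_{h\Sigma_m}\simeq\Tot\big((O^{\otimes m})_{h\Sigma_m}\big),
\end{equation}
and the same holds with coefficients in $\K(m)$.

One implication of the theorem was just proved. For the other, let $P'\subset P$ consist of the polynomial cochains on $\Wb V$, and put $A=F_1P=F_1P'$. We claim that
\begin{equation*}
u:\ F_2M_1P=A\oplus(A^{\otimes2})_{h\Sigma_2}\longrightarrow F_2P'
\end{equation*}
has a section up to homotopy. It suffices to show that the map from $\gr_2P'=N(\Sym^2\Wb V)^\vee$ to the cofiber of $\gr_2u$ is null. By \eqref{tot}, this cofiber is $\Tot\Phi(\Wb V)$, where
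\begin{equation*}
\Phi(U)=\operatorname{cofiber}\big((U^\vee\otimes U^\vee)_{h\Sigma_2}\to(\Sym^2U)^\vee\big).
\end{equation*}
The displayed map is an equivalence on cross effects, so $\Phi$ is additive, and $\Phi(\Z)$ has no homology in negative degrees.

All of this is natural in the simplicial abelian group $\Wb V$. We may therefore assume that its normalization is either $\Z$ in degree $n\ge1$, or an injection $\Z\to\Z$ in degrees $n+1$ and $n$. The cofiber then has cohomology in degrees at most $n$, respectively $n+1$. By d\'ecalage \cite[I.4.3.2]{Il}, $\Sym^2\Wb V\simeq\Sigma^2\Lambda^2V$ has homotopy only in degrees at least $n+2$, and this homotopy is finite in the second case. So $\gr_2P'$ has cohomology in degrees at least $n+2$, respectively $n+3$. Since $\Z$ has global dimension one, the map is null, as claimed.

Now a $2$-morphism gives an algebra map $g:M_2P\to\C(X)$, whose linear part corresponds to a map $f:X\to\Wb V$. On $F_2M_1P$ we have $g=f^*u$. By Lemma \ref{cells}\,a), $g$ determines a homotopy class $\bar g:F_2P\to\C(X)$. By the claim, its restriction to $F_2P'$ is homotopic to $f^*$. Since $F_2P/F_2P'$ is degreewise free, we may assume that $\bar g$ extends $f^*$.

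By Dold-Kan, $\bar g$ assigns to each simplex $x$ of $X$, compatibly with the simplicial operators, a linear form on $F_2\Ob(\Wb H)$ extending evaluation at $f(x)$. By \eqref{basis}, such a form is evaluation at a unique simplex of $\Wb G_2Y$ over $f(x)$. This defines a lift $X\to\Wb G_2Y$ of $f$. \qed

\section{Proof of Theorem \ref{main}\,ii)}

The proof is divided into a series of lemmas. The associative part of an $R$-morphism gives a map between truncated group rings. The rest of the structure forces this map to respect the groups modulo a power of each small prime. We then correct it $p$-adically and assemble the corrections.

The case $s=1$ is the Dold-Kan correspondence, so we assume $s\ge2$. We write $J=I/I^{s+1}$, where $I$ is the augmentation ideal of $\Z[H]$.

\subsection{Twisting cochains}

For a nilpotent simplicial ring $L$ without unit, let $\Tw(L)$ be the reduced simplicial set whose $n$-simplices are the twisting cochains from the normalized chains of $\Delta^n$ to $NL$. A map $X\to\Tw(L)$ is a twisting cochain on $X$. Szczarba \cite{Sz,HT} associates a twisting cochain naturally to each twisting function. On a simplex $x$ of $\Wb(1+L)$ it has the form $\sum\pm(w_k(x)-1)$, where each $w_k(x)$ is a word in simplicial operators applied to the coordinates of $x$.

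\begin{lemma}\label{tw}
The resulting map $\Wb(1+L)\to\Tw(L)$ is a weak equivalence of Kan complexes.
\end{lemma}

\begin{proof}
Both functors send a surjection to a Kan fibration whose fiber is their value on the kernel. For $\Tw$ this holds because Maurer-Cartan elements lift along filtered surjections of nilpotent differential graded rings with acyclic graded kernel. We may thus assume $L^2=0$. The map is then a natural homomorphism between simplicial abelian groups, both with normalization $\Sigma NL$. It is therefore multiplication by an integer, and its value on edges shows that this integer is $\pm1$.
\end{proof}

Let $\tau\in\C(\Wb H)\otimes NJ$ be the twisting cochain of the homomorphism $H\to1+J$. Modulo $J^{w+1}$, its formula is polynomial of weight at most $w$. So $\tau$ is a Maurer-Cartan element of the nilpotent differential graded ring $\sum_{w\le s}F_wP\otimes NJ^w$. By Lemma \ref{cells}\,a), the map
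\begin{equation*}
\sum_{w\le s}F_wM_sP\otimes NJ^w\longrightarrow\sum_{w\le s}F_wP\otimes NJ^w
\end{equation*}
is a surjective quasi-isomorphism on each $J$-adic layer. We fix a Maurer-Cartan lift $\tilde\tau$ of $\tau$.

An $R$-morphism $g$, with $R\ge s$, restricts to a map $M_sP\to\C(X)$. Then $g(\tilde\tau)$ is a twisting cochain on $X$, and Lemma \ref{tw} turns it into a homotopy class
\begin{equation*}
\alpha(g):X\to\Wb(1+J).
\end{equation*}
Its projection to $\Wb(J/J^2)=\Wb V$ is the linear part of $g$.

\subsection{Extending an $R$-morphism}

Fix a prime $p$ and an integer $t\ge1$. Let $\Ob_t\subset\Ob\otimes\Z_p$ be the subring generated by $F_t$. It is a natural Hopf subalgebra, and it defines a subalgebra $P_t\subset P\otimes\Z_p$.

For $m_i\le t$, let $a_i$ be the largest integer with $m_ip^{a_i}\le t$, and put $b_{ij}=\binom{x_i}{p^j}$ for $0\le j\le a_i$. Then $\Ob_t(\Pi)$ has the basis
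\begin{equation}\label{basist}
\prod_{i,j}b_{ij}^{\,k_{ij}},\qquad k_{ij}<p\ \text{ whenever }\ j<a_i.
\end{equation}
Indeed, in one variable, a comparison of leading coefficients shows that the monomials in $b_0,\dots,b_{a-1}$ with exponents less than $p$ form a basis of the $\Z_p$-valued polynomials of degree less than $p^a$. A product of two of these has degree less than $p^{a+1}$. Hence the span of \eqref{basist} is a ring, and it contains $F_t$.

\begin{lemma}\label{extend}
If $t\ge s$ and $R\ge2t(td+2)$, then the map $M_sP\to\C(X;\Z_p)$ defined by an $R$-morphism factors through $MP_t$.
\end{lemma}

\begin{proof}
Define a second filtration $F'$ on $\Ob\otimes\Q_p=\Q_p[x_i]$ by giving $x_i$ weight $2m_i-1$, and restrict it to $\Ob_t$. A basis element \eqref{basis} of $F_m$ has new weight at most $2m-1$, with equality only for the coordinates $x_i$ with $m_i=m$. Hence homomorphisms and the group law respect $F'$. On $\gr'$, homomorphisms act through the maps they induce on the groups $\Lie_m$, and the group law becomes addition. By \eqref{basist}, we obtain
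\begin{equation*}
\gr'\Ob_t(\Wb H)\otimes\F_p=\Psi(\Wb\mathfrak g),\qquad\mathfrak g=\bigoplus_{m\le t}\Lie_mV.
\end{equation*}
Here, for a graded lattice $\mathfrak v$, the ring $\Psi(\mathfrak v)$ is the reduction modulo $p$ of the ring generated by the divided powers $y^j/j!$ with $y\in\mathfrak v_m^\vee$ and $jm\le t$. The functor $\Psi$ sends sums to tensor products. Its values are tensor products of rings $\F_p[y]$ with $y$ of weight less than $2t$, and rings $\F_p[y]/y^p$ with $y^p$ of weight less than $2t$.

Write $B\Psi$ for $B$ of the augmentation ideal of $\Psi$. We claim that $B\Psi(\mathfrak v)_w$ has homology only in degrees at least $w/2t-1$. The argument is a transfer of vanishing lines, as in \cite{GKR}. The derived indecomposables are the colimit over $n$ of the $n$-fold desuspensions of the reduced $n$-fold bar constructions \cite{F11}. The bar construction of $\F_p[y]$ has one reduced homology class, of degree $1$ and $y$-degree $1$. By induction, the part of $y$-degree $j$ in the $n$-fold bar construction has homology in degrees at least $j+n-1$. This proves the claim for $\F_p[y]$. It follows for $\F_p[y]/y^p$, which is the homotopy cofiber of $\F_p[y^p]\to\F_p[y]$, and for tensor products, which $B$ sends to sums.

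In particular $\mathfrak v\mapsto B\Psi(\mathfrak v)_w$ is additive. Filtering by arity and applying \eqref{tot} in each weight gives
\begin{equation*}
B(\gr'P_t)_w\otimes\F_p\simeq\Tot B\Psi(\Wb\mathfrak g)_w.
\end{equation*}
The normalization of $V$ vanishes above degree $d-1$, so that of $\Wb\mathfrak g$ vanishes above $t(d-1)+1\le td$. By additivity, the right side has homology only in degrees at least $w/2t-1-td$, which exceeds $1$ when $w>R$. The same then holds over $\Z_p$, since $B(\gr'P_t)_w$ is finitely generated and free in each degree.

Let $M'_RP_t$ be formed using $F'$. The map $P_t\to\C(Y;\Z_p)$ is filtered, so the $R$-morphism induces a map $M'_RP_t\to\C(X;\Z_p)$. It extends to $MP_t$ by Lemma \ref{cells}\,c). Finally, $M_sP$ maps into $M'_RP_t$, because $F_w\subset F'_{2w}$ and $2s\le R$.
\end{proof}

\subsection{Group elements modulo $p^c$}

Let $\Lambda$ be the ring of Witt vectors of length $c$ of $\overline{\F}_p$. We use Mandell's theorem in the following form \cite{M01}, \cite[\S\S1, 3]{M06}. Let $K$ be a connected, levelwise finite Kan complex whose homotopy groups are $p$-groups. Then the natural map from $K$ to the derived space of algebra maps $\C(K)\to\Lambda$ is a weak equivalence. Consequently, every algebra map $M\C(K)\to\C(X;\Lambda)$ is homotopic to one induced by a map $X\to K$.

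\begin{lemma}\label{rigid}
Let $c\geq1$, $t=sp^c$ and $R\ge2t(td+2)$. For any $R$-morphism $g$, the reduction of $\alpha(g)$ modulo $p^c$ is homotopic to a map into $\Wb\bar H$, where $\bar H$ is the image of $H$ in $1+J/p^c$.
\end{lemma}

\begin{proof}
By \eqref{basist} and Fermat's little theorem,
\begin{equation*}
\Ob_t(\Pi)/p=\F_p[b_{ij}]\big/\big(b_{ij}^p-b_{ij}:j<a_i\big).
\end{equation*}
The spectrum of this ring is a group scheme which is a finite disjoint union of affine spaces. Its components are indexed by the residues of the $x_i$ modulo $p^{a_i}$. They form a finite $p$-group, which is naturally a quotient of $\Pi$. Applying this to $H$ gives a simplicial finite $p$-group $Q$, and we put $K=\Wb Q$. Lifting idempotents identifies $\C(K;\Z/p^c)$ with a subalgebra of $P_t/p^c$.

We show that this subalgebra contains the image of $F_sP$. Given $z_0\in F_s\Ob$, define $z_{j+1}=(z_j^p-z_j)/p$. Then $z_j\in F_{sp^j}\Ob\subset\Ob_t$ for $j\le c$. We claim that $z_j$ is constant modulo $p^{c-j}$ on each component. This is vacuous for $j=c$. If $z_{j+1}\equiv k$ modulo $p^{c-j-1}$ on a component, with $k\in\Z$, then $z_j$ is a root of $T^p-T-pk$ modulo $p^{c-j}$. By Hensel's lemma this polynomial is a product of pairwise comaximal linear factors. Since the component is connected, $z_j$ equals one of their roots. The case $j=0$ is our assertion.

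It follows that $H\to\bar H$ factors through $Q$, and that the reduction of $\tilde\tau$ comes from $M\C(K;\Z/p^c)\otimes NJ$. Its image in $\C(K;\Z/p^c)\otimes NJ$ is the twisting cochain of $Q\to\bar H$, as one sees by pulling back to $\Wb H$. Now Lemma \ref{extend} gives an algebra map
\begin{equation*}
M\C(K;\Z/p^c)\to MP_t/p^c\to\C(X;\Z/p^c)
\end{equation*}
that sends $\tilde\tau$ to $g(\tilde\tau)$. By Mandell's theorem, over $\Lambda$ it is homotopic to one induced by a map $X\to K$. By Lemma \ref{tw}, $\alpha(g)$ is therefore homotopic in $\Wb(1+J\otimes\Lambda)$ to a map into $\Wb\bar H$.

It remains to descend this homotopy to $\Z/p^c$. Two twisting functions $\varphi,\varphi'$ give homotopic maps if and only if they are equivalent \cite[\S\S20--21]{May}. This means that there are functions $\psi:X_n\to1+J_n\otimes\Lambda$, equal to $1$ on the base point and commuting with the degeneracies and the faces other than $d_0$, such that
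\begin{equation*}
\varphi'(x)\,d_0\psi(x)=\psi(d_0x)\,\varphi(x).
\end{equation*}
These equations are linear in $\psi$, and in our case their coefficients are defined over $\Z/p^c$. Applying a linear retraction $\Lambda\to\Z/p^c$ to a solution gives a solution over $\Z/p^c$.
\end{proof}

\subsection{From ring isomorphisms to Hopf isomorphisms}

A truncated group ring $\Z[\Pi]/I^{s+1}$ has a coproduct with values in $\Z[\Pi\times\Pi]/I^{s+1}$, and likewise over other coefficient rings. Group-like and primitive elements are defined with respect to it. A \textbf{Hopf map} is a map of augmented rings preserving it.

The next lemma is a $p$-adic version, with control of denominators, of the retraction argument of Campos, Petersen, Robert-Nicoud and Wierstra \cite[\S1]{CPRW}. The iteration in its proof is theirs. Put $e=\lfloor\log_ps\rfloor$.

\begin{lemma}\label{correct}
Let $a=(a_n)$ be automorphisms of the augmented rings $\Z_p[H_n]/I^{s+1}$ inducing the identity on $I/I^2$. Assume that $a\rho a^{-1}$ is a Hopf map for every simplicial operator $\rho$. If $p\le s$, assume also that $a\equiv1$ modulo $p^{2e+2}$. Then there are Hopf automorphisms $b=(b_n)$, inducing the identity on $I/I^2$, such that $ba$ is simplicial.
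\end{lemma}

\begin{proof}
Let $\ell$ be the convolution logarithm of the identity of the truncated group ring. It is a sum of $s$ terms with denominators $1,\dots,s$, so $p^e\ell$ is integral. It preserves the powers of $I$, commutes with Hopf maps, and sends a group-like $h$ to $\log h$. It is a projection onto the primitives. For a derivation $D$ along a group homomorphism $\rho$, define $\pi D$ on group elements by
\begin{equation*}
(\pi D)(x)=\ell\big(D(x)\rho(x)^{-1}\big)\,\rho(x).
\end{equation*}
The function $x\mapsto D(x)\rho(x)^{-1}$ is a crossed homomorphism for conjugation, and $\ell$ commutes with conjugation. So $\pi D$ is again a derivation. It is compatible with coproducts, because the values of $\ell$ are primitive. The operator $\pi$ is idempotent and commutes with composition, on either side, with group homomorphisms.

We measure errors in two ways. If $p\le s$, put $\iota=1$ and let $O(n)$ mean divisible by $p^n$. If $p>s$, put $\iota=0$. In that case an element is $O(n)$ if it lies in $I^{n+1}$, and a map is $O(n)$ if it sends $I^j$ to $I^{j+n}$ for all $j\ge1$. In both cases $\ell$ and $\pi$ send $O(n)$ to $O(n-e)$. Put $\gamma=e+\iota+1$. All exponentials and logarithms below are finite sums, and we estimate their terms using $v_p(j!)\le\iota(j-1)$ for $j\le s$.

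For a family of maps $u$, let $\delta u$ be the family $u\rho-\rho u$ indexed by the simplicial operators. It satisfies the Leibniz rule. Put $D=\log a$ and $E=\pi D$. We show that if
\begin{equation}\label{ind}
a-1=O(\gamma),\qquad E=O(\gamma),\qquad\delta a=O(n),\qquad n\ge\gamma,
\end{equation}
then $a'=\exp(-E)\,a$ satisfies \eqref{ind} with $n+1$ in place of $n$. Here $\exp(-E)$ is an integral Hopf automorphism, congruent to $1$ up to $O(\gamma)$ and trivial on $I/I^2$. So $a'-1=O(\gamma)$, and $a'\rho a'^{-1}$ is again Hopf. The hypotheses of the lemma give \eqref{ind} with $n=\gamma$.

Let $\epsilon=a\rho a^{-1}-\rho$. Both $\delta a$ and $\delta D$ equal $\epsilon+O(n+\gamma-\iota)$. For a group element $x$ we have $\epsilon(x)\rho(x)^{-1}=h-1$ with $h$ group-like, and so
\begin{equation*}
\ell(h-1)=\log h=h-1+O(n+\gamma-\iota).
\end{equation*}
Since $\delta E=\pi\delta D$, we get
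\begin{equation*}
\delta E=\epsilon+O(n+\gamma-\iota-e)=\epsilon+O(n+1)
\end{equation*}
on group elements. The estimate then holds for the maps themselves. For $p\le s$ this is by linearity, and for $p>s$ it is because $\epsilon$ is a derivation up to $O(2n)$. Hence
\begin{equation*}
\delta a'=\delta a-\delta E+O(n+\gamma-\iota)=O(n+1).
\end{equation*}
Moreover $\log a'=D-E+O(2\gamma-\iota)$ and $\pi(D-E)=0$. Thus $\pi\log a'=O(2\gamma-\iota-e)=O(\gamma+1)$, which completes the step.

Iterating, we obtain Hopf automorphisms $b^{(k)}$ with $\delta(b^{(k)}a)\to0$. They lie in a countable product of compact $p$-adic groups, and any limit point $b$ has the required property.
\end{proof}

\subsection{End of the proof}

Let $g$ be an $R$-morphism, with $R=4ds^{12}$, whose linear part is a quasi-isomorphism.

We first arrange that the linear part is homotopic to an isomorphism $f$. Wedging $X$ with the contractible complex $\Delta^n/\Lambda^n_0$, for $2\le n\le d$, adds an elementary acyclic summand to its chains. Using such summands we can make the linear part surjective in degrees at least $2$, within its homotopy class. It is then surjective in degree $1$ as well. Its kernel is a direct summand and a sum of elementary acyclic complexes, which we add to $Y$ in the same way. These changes affect neither the hypothesis nor the conclusion.

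For a commutative ring $S$, let $\Iso(S)$ be the set of simplicial Hopf isomorphisms
\begin{equation*}
S[GX]/I^{s+1}\longrightarrow S[H]/I^{s+1}
\end{equation*}
inducing $f$ on $I/I^2$.

\begin{lemma}
The set $\Iso(\Z_p)$ is non-empty for every prime $p$.
\end{lemma}

\begin{proof}
Suppose first that $p\le s$, and take $c=3e+2$. Then $t=sp^c\le s^6$, so $R\ge2t(td+2)$ and Lemma \ref{rigid} applies. Let $\tilde H\subset1+J\otimes\Z_p$ be the preimage of $\bar H$. Since $\Wb$ sends surjections to Kan fibrations, $\alpha(g)$ is homotopic to a map into $\Wb\tilde H$. The projection $\tilde H\to V\otimes\Z_p$ is also surjective, so we may assume that the linear part of this map is exactly $f$. The corresponding homomorphism $GX\to\tilde H$ induces an isomorphism of simplicial rings
\begin{equation*}
\alpha:\Z_p[GX]/I^{s+1}\longrightarrow\Z_p[H]/I^{s+1}.
\end{equation*}

For each free generator $x$ of $(GX)_n$, choose $h\in H_n$ with $\alpha(x)\equiv h$ modulo $p^c$. Choose also $y\in H_n$ so that $\beta(x)=hy^{p^c}$ has abelianization $f(x)$. The binomial theorem gives $y^{p^c}\equiv1$ modulo $p^{c-e}$. So $\beta$ is a levelwise Hopf isomorphism inducing $f$, and $\beta\equiv\alpha$ modulo $p^{2e+2}$. Lemma \ref{correct} applies to $a=\beta\alpha^{-1}$. The map $b\beta=(ba)\alpha$ is then both Hopf and simplicial.

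If $p>s$, no congruence is needed. We take any representative $\alpha$ of $\alpha(g)$ with linear part $f$, take any levelwise group homomorphism $\beta$ lifting $f$, and conclude in the same way.
\end{proof}

An element of $\Iso(S)$ is determined by its values on the finitely many non-degenerate generators of $GX$, and these are subject to polynomial equations. So $\Iso$ is an affine scheme of finite type over $\Z$. The same holds for the group scheme $\mathcal U$ of simplicial Hopf automorphisms of the target that are trivial on $I/I^2$. Over $\Q$, the group $\mathcal U$ is unipotent, and $\Iso$ is a non-empty $\mathcal U$-torsor.

A unipotent group over $\Q$ is an iterated extension of additive groups. Its torsors are therefore trivial, and its rational points are dense in its points over the finite adeles. Choose $\phi\in\Iso(\Q)$ and elements $\phi_p\in\Iso(\Z_p)$, with $\phi_p=\phi$ for almost all $p$. Since $\prod_p\mathcal U(\Z_p)$ is open, there are $u\in\mathcal U(\Q)$ and $k_p\in\mathcal U(\Z_p)$ with $\phi_p\phi^{-1}=k_pu$ for all $p$. Then $u\phi=k_p^{-1}\phi_p$ is integral at every prime, so it belongs to $\Iso(\Z)$.

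Finally, the group-like elements of $\Z[\Pi]/I^{s+1}$ form the group $\Pi/\Gamma_{s+1}\Pi$. Indeed, this group embeds by Magnus's theorem. Conversely, if $h$ is group-like and $h-1\in I^m$, then the class of $h-1$ in $U^{\otimes m}$ is primitive and so lies in $\Lie_mU$. We can divide $h$ by an element of $\Gamma_m\Pi$ and continue with $m+1$. Passing to group-like elements in $u\phi$ thus gives an isomorphism $G_sX\to G_sY$ with linear part $f$. \qed

\end{document}
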